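\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\bF}{\mathbb F}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\alg}{{\mathrm{alg}}}
\newcommand{\sep}{{\mathrm{sep}}}

\begin{document}

\title[Almost strong expansion]{The obstructions to almost strong expansion\\ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial $P\in\bF_q[x,y]$ of bounded degree is an {\sl almost strong expander\/} if $P(A,B)$ misses only $o(q)$ elements of $\bF_q$ whenever $|A|,|B|\ge q^{1-c}$, for a fixed $c>0$. Tao gave a partial classification in large characteristic, leaving one case as an implicit condition on covers of curves. We complete the classification, in every characteristic.

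There are four obstructions, each an explicit shape for $P$. Two involve a non-injective endomorphism of the additive or the multiplicative group. One is a left composition factor that does not permute $\bF_q$. The last comes from a nonabelian affine group and occurs only in small characteristic. As a consequence, almost strong expansion for $A=B$ implies it for all pairs $A,B$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and background}

Can two large subsets of a finite field be chosen so that a given polynomial misses a positive proportion of the field on their product? We attach to the polynomial a single cover of the line, and show that it decides the question. \S\ref{results} states the answer, and \S\ref{history} compares it with earlier work.

\subsection{Statement of results}\label{results}

In characteristic $p$, an {\sl additive polynomial\/} is one of the form $L(t)=\sum_i\lambda_it^{p^i}$. In characteristic $0$ it is one of the form $\lambda t$. We allow $L=0$. Suppose $p^i\equiv1\bmod m$ whenever $\lambda_i\ne0$. Then we call $L$ {\sl $m$-homogeneous}, and define its twist by $a$ to be
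$$L_a(t)=\sum_i\lambda_i\,a^{(p^i-1)/m}\,t^{p^i}.$$
Thus $\alpha L_a(t)=L(\alpha t)$ if $\alpha^m=a$.

\begin{defn}\label{obs}
A polynomial $P\in K[x,y]$ is {\sl obstructed\/} over the field $K$ if $P=h(Q)$, with $h\in K[t]$ and $Q\in K[x,y]$, and one of the following holds.
\begin{itemize}
\item[(a)] The polynomial $h$ does not permute $K$.
\item[(b)] $Q=a(x)+b(y)+L(R(x,y))$, with $L$ additive and not injective on $K$.
\item[(c)] $Q=a(x)\,b(y)\,R(x,y)^m$, with $m\ge0$ and $t\mapsto t^m$ not injective on $K^*$.
\item[(d)] After possibly exchanging $x$ and $y$,
$$Q=a(x)\bigl(b(x)+L_{a(x)}(R(x,y))\bigr)^m.$$
Here $m>1$, the map $t\mapsto t^m$ is injective on $K^*$, and $L\neq0$ is additive, $m$-homogeneous and not injective on $K$.
\end{itemize}
All of $a,b,L,R$ are polynomials over $K$, except that in (d) we allow $b\in K(x)$ and $R\in K(x)[y]$. The {\sl complexity\/} of the obstruction is the maximum of $m$ and the degrees of all polynomials, numerators and denominators that appear.
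\end{defn}

The choices $L=0$ and $m=0$ give the familiar non-expanders $h(a(x)+b(y))$ and $h(a(x)b(y))$.

\begin{thm}[Expansion]\label{main}
For each $D$ there is a constant $C$ with this property. Let $\bF_q$ be any finite field, and let $P\in\bF_q[x,y]$ have degree at most $D$. Then either $P$ has an obstruction of complexity at most $C$, or
\begin{equation}\label{bound}
|\bF_q\setminus P(A,B)|\le Cq\Bigl(\frac{q^{15/8}}{|A||B|}\Bigr)^{1/2}
\quad\text{for all nonempty }A,B\subset\bF_q.
\end{equation}
\end{thm}

\begin{thm}[Converse]\label{converse}
For each $C$ there is a constant $C'$ with this property. Suppose $q\ge C'$ and $P\in\bF_q[x,y]$ has an obstruction of complexity at most $C$. Then some $A\subset\bF_q$ has
$$|A|\ge q/C'\quad\text{and}\quad|P(A,A)|\le(1-1/C')q.$$
\end{thm}

So, for $q$ large in terms of $D$, the two alternatives of Thm.~\ref{main} exclude each other. Since the converse uses a single set, the symmetric and asymmetric notions of almost strong expansion coincide. The list is shorter when the characteristic exceeds the degree.

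\begin{cor}\label{tame}
Let $P\in\bF_q[x,y]$ be nonconstant, of degree less than the characteristic. Then $P$ is obstructed if and only if $P=h(Q)$ over $\bF_q$, where either $h$ does not permute $\bF_q$, or $Q$ is one of
$$a(x)+b(y),\qquad a(x)b(y),\qquad a(x)b(y)R(x,y)^\ell\quad(\ell\text{ prime},\ \ell\mid q-1).$$
\end{cor}

The constant $C$ comes from a compactness argument. We have not tried to improve the exponent $15/8$.

\subsection{Sum-product estimates and Tao's partial classification}\label{history}

Elekes and R\'onyai \cite{ER} singled out $h(a+b)$ and $h(ab)$ as the real polynomials that fail to expand. Over finite fields, expansion for large sets was studied by Vu \cite{Vu}, Bukh and Tsimerman \cite{BT}, and Hart, Li and Shen \cite{HLS}, among others.

The closest work is Tao's \cite{Ta}, which assumes the characteristic is large in terms of $D$. He shows that, outside those two shapes, $|P(A,B)|\gg q$ once $|A||B|$ exceeds a large multiple of $q^{15/8}$. This is {\sl moderate\/} expansion. For almost strong expansion he must also exclude composite polynomials, and all $P$ that satisfy an identity
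\begin{equation}\label{constraint}
P(f(v),g(w))=H(\psi(v,w)).
\end{equation}
Here $f,g,H$ are functions on unspecified curves $V,W,U$, with $\deg H\ge2$, and $\psi$ maps $V\times W$ to $U$. He calls this classification partially satisfactory.

Three things remained: to solve \eqref{constraint}, to decide which solutions really prevent expansion, and to treat small characteristic. Power residues are a well known source of solutions. The point of Thm.~\ref{main} is that Def.~\ref{obs} lists everything. Ex.~\ref{excubic} shows that a solution of \eqref{constraint} may still expand.

We use several ideas from earlier work. The fourth moment argument of \S\ref{count} is Tao's. Lem.~\ref{mixing} is a Galois form of his algebraic regularity lemma, whose restriction on the characteristic was removed by Pillay and Starchenko \cite{PS} and by Hrushovski. The use of the group configuration in \S\ref{infinite} follows Elekes and Szab\'o \cite{ES} and Hrushovski. In \S\ref{constants} we read bijectivity from the Frobenius coset of a monodromy group, as in the theory of exceptional covers \cite[\S2]{Fr}. Shape (d) is a twist of the sublinearized polynomials in Cohen's work on exceptional polynomials \cite{Co}.

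\subsection{Notation}

Throughout, $K$ is a perfect field and $k$ is its algebraic closure. All fields lie in one large algebraically closed field. We write $F^\sep$ and $F^\alg$ for the separable and algebraic closures of $F$. The {\sl mixed part\/} of a polynomial $Q$ is
$$Q^\natural=Q(x,y)-Q(x,0)-Q(0,y)+Q(0,0).$$
Norms of functions on finite sets use counting measure. The norm of a matrix is its $\ell^2$ operator norm.

Call $Q\in K[x,y]$ {\sl closed\/} if $k(Q)$ is algebraically closed in $k(x,y)$. Every nonconstant $P\in K[x,y]$ is $h(Q)$ with $h\in K[t]$ and $Q\in K[x,y]$ closed. Indeed, a subfield of $K(x,y)$ of transcendence degree one over $K$ that contains a nonconstant polynomial is generated by a polynomial \cite[\S1.2]{Sc}. Apply this to the algebraic closure of $K(P)$ in $K(x,y)$. By Galois descent, the resulting $Q$ is closed.

\section{Covers that split over a product of curves}\label{geometry}

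This section solves \eqref{constraint}. We fix a closed $Q\in K[x,y]$ that involves both variables, and put $z=Q(x,y)$. \S\ref{affine} finds the possible curves $U$. Then \S\ref{shapes} recovers $Q$ from $U$, and \S\ref{infinite} treats the case where there are infinitely many $U$.

\subsection{The product closure}\label{affine}

Put
$$M=k(x)^\sep\,k(y)^\sep,\qquad E=M\cap k(z)^\sep.$$
We call $E$ the {\sl product closure\/} of $k(z)$. The group $\Gal(M/k(x,y))$ is the product $\Gamma_x\times\Gamma_y$ of the absolute Galois groups of $k(x)$ and $k(y)$. It preserves $E$. Since $Q$ is closed, its fixed field in $E$ is $k(z)$. Therefore $E/k(z)$ is Galois, and its group is a quotient of $\Gamma_x\times\Gamma_y$.

\begin{prop}[Affine monodromy]\label{structure}
Let $E_0/k(z)$ be a finite Galois subextension of $E$, with group $G$. Then $E_0=k(u)$ for some $u$ such that
\begin{equation}\label{H}
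z=c+\gamma L(u)^m,\qquad G=\{u\mapsto\zeta u+\tau\mid\zeta\in\mu_m,\ \tau\in T\}.
\end{equation}
Here $c\in k$, $\gamma\in k^*$, $m$ is invertible in $k$, and $T\le k$ is a finite additive subgroup stable under $\mu_m$. Also, $L(t)=\prod_{\tau\in T}(t-\tau)$.
\end{prop}

\begin{proof}
Let $U$ be the smooth projective curve with function field $E_0$. Choose smooth projective Galois covers $V$ and $W$ of the $x$-line and the $y$-line with $E_0\subset k(V\times W)$. This gives a dominant rational map $\psi$ from $V\times W$ to $U$. Since $Q$ involves both variables, the polar curves of $z$ on $V\times W$ are exactly the curves $\{v\}\times W$ and $V\times\{w\}$ with $v$ or $w$ over $\infty$.

Suppose $U$ has positive genus, and embed it in its Jacobian. A rational map from $V\times W$ to an abelian variety is a morphism of the form $\alpha(v)+\beta(w)$. On a polar curve $V\times\{w\}$, the map $\psi$ takes values in the finite fiber of $U$ over $\infty$. So $\alpha$ is constant. Likewise $\beta$ is constant, contrary to dominance. Hence $U$ has genus $0$.

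Suppose two points of $U$ lie over $\infty$. Take a coordinate $u$ on $U$ with its zero and pole at these points. Its divisor on $V\times W$ is supported on the polar curves of $z$. So, for $w_1$ not over $\infty$, the function $u(v,w)/u(v,w_1)$ has no zero or pole on a general curve $V\times\{w\}$. Thus $u=\alpha(v)\beta(w)$. Both factors are nonconstant, because $z\in k(u)$ involves both variables.

For each $\lambda\in k^*$, the curve $\alpha\beta=\lambda$ contains points where $z$ is finite. So $u=0$ and $u=\infty$ are the only points of $U$ over $\infty$. As $G$ is transitive on them, an element $g$ of $\Gamma_x$ or $\Gamma_y$ exchanges them. Say $g\in\Gamma_x$. Then $g(\alpha)\beta$ is a constant multiple of $(\alpha\beta)^{-1}$. This puts $\beta^2$ in $k(V)$, which is impossible.

So exactly one point of $U$ lies over $\infty$. Take a coordinate $u$ with its pole there. Then $z$ is a polynomial in $u$ of degree $|G|$, and $G$ acts on $u$ by affine maps. Let $T$ be its group of translations and $\mu_m$ its group of multipliers. If $m>1$, choose an element whose multiplier generates $\mu_m$, and move its fixed point to $u=0$. Now $G$ has the stated form. The invariant $L(u)^m$ has degree $|G|$, so $z$ is an affine function of it.
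\end{proof}

The polynomial $L$ is additive. Since $\mu_m$ acts freely on $T\setminus\{0\}$, we have $L(\zeta t)=\zeta L(t)$ for $\zeta\in\mu_m$. So in positive characteristic $L$ is $m$-homogeneous. In characteristic $0$, we have $T=0$ and $L(t)=t$.

\subsection{Recovering the polynomial from the cover}\label{shapes}

\begin{prop}\label{forms}
In \eqref{H}, assume that $c$, $\gamma$ and the coefficients of $L$ lie in $K$.
\begin{itemize}
\item[(i)] If $m>1$, then $Q=c+a(x)b(y)R^m$ for polynomials $a,b,R$ over $K$.
\item[(ii)] If $m=1$, then $Q^\natural=\gamma L(R)$ for some $R\in K[x,y]$ with $R(0,0)=0$.
\item[(iii)] If $m>1$ and $T\ne0$, then, after possibly exchanging $x$ and $y$,
$$Q=c+\gamma a\bigl(b+L_a(R)\bigr)^m$$
with $a\in K[x]$, $b\in K(x)$ and $R\in K(x)[y]$. Moreover $|G|\le\deg Q$.
\end{itemize}
\end{prop}

\begin{proof}
Keep $V$ and $W$ from the last proof. Let $V^\circ$ and $W^\circ$ be the parts that lie over the affine lines. As $u$ is integral over $k[x,y]$, it is a regular function on the smooth surface $V^\circ\times W^\circ$.

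(i) Consider an irreducible factor of $Q-c$ over $k$ that involves both variables. The map $V^\circ\times W^\circ\to\mathbb A^2$ is unramified over the generic point of its zero set. Since $Q-c=\gamma L(u)^m$, the multiplicity of this factor is divisible by $m$. Sort the factors of $Q-c$ into those in $x$ alone, those in $y$ alone, and the rest. Each of the three sets is stable under $\Gal(k/K)$. This gives (i).

(ii) Choose $v_0\in V^\circ$ and $w_0\in W^\circ$ over $0$. Put
$$R=u(v,w)-u(v,w_0)-u(v_0,w)+u(v_0,w_0).$$
Both $\Gamma_x$ and $\Gamma_y$ act on $u$ by translations, so they fix $R$. Hence $R\in k[x,y]$. Additivity gives $\gamma L(R)=Q^\natural$. Two polynomial solutions of this equation differ by a constant. So $R$ is the only one that vanishes at the origin, and it has coefficients in $K$.

(iii) The images of $\Gamma_x$ and $\Gamma_y$ are commuting normal subgroups that generate $G$. A nontrivial normal subgroup of $G$ contains a nontrivial translation: if it has an element outside $T$, take the commutator with a nonzero element of $T$. The centralizer of a nontrivial translation is $T$. So if both images were nontrivial, both would lie in $T$, contrary to $m>1$.

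We may therefore assume that $\Gamma_y$ fixes $u$. Then $u\in k[V^\circ][y]$, and $\deg_yQ=|G|\deg_yu\ge|G|$. Write $L(u)=\alpha S$, with $\alpha\in k(V)$ and $S$ monic in $y$. Comparing leading coefficients in \eqref{H} shows that $a=\alpha^m$ lies in $K[x]$. Next, $S$ is the monic $m$th root of $(Q-c)/(\gamma a)$. Since $m$ is invertible, $S\in K(x)[y]$. Put
$$b=S(x,0),\qquad R=(u-u|_{y=0})/\alpha.$$
An element of $\Gamma_x$ that sends $u$ to $\zeta u+\tau$ multiplies both $\alpha$ and $u-u|_{y=0}$ by $\zeta$. So $R\in k(x)[y]$. Additivity gives $L(\alpha R)=\alpha(S-b)$, that is, $L_a(R)=S-b$. Again $R$ is the only solution in $k(x)[y]$ that vanishes at $y=0$. Hence $R\in K(x)[y]$.
\end{proof}

\subsection{Infinite product closures}\label{infinite}

\begin{cor}\label{grouplike}
If $E/k(z)$ is infinite, then $Q=a(x)+b(y)$ or $Q=c+a(x)b(y)$ over $K$.
\end{cor}

\begin{proof}
Take a finite Galois subextension with $|G|>(\deg Q)^2$, and apply Prop.~\ref{forms} over $k$. Suppose first that $m\le\deg Q$. Then $|T|>\deg Q$. Case (iii) is impossible, so $m=1$. Comparing degrees in (ii) gives $Q^\natural=0$, which is the additive shape.

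Suppose $m>\deg Q$. Then $R$ in (i) is constant, so $Q=c+a(x)b(y)$ over $k$. The constant $c$ is the only value for which $Q-c$ vanishes on a line $x=\text{const}$. Hence $c\in K$, and $Q-c$ factors in the same way over $K$.
\end{proof}

\begin{prop}\label{dominant}
If $E/k(z)$ is finite, then this map $\mathbb A^4\to\mathbb A^4$ is dominant:
$$\Phi(x,x',y,y')=\bigl(Q(x,y),\,Q(x',y),\,Q(x,y'),\,Q(x',y')\bigr).$$
\end{prop}

\begin{proof}
Suppose the four coordinates are algebraically dependent over $k$. The first two, $z$ and $z'=Q(x',y)$, are independent. Let $\mathcal C$ be the plane curve over $k(x,x')$ parametrized by $t\mapsto(Q(x,t),Q(x',t))$. The last two coordinates form a generic point of $\mathcal C$ over $k(x,x',y)$. So $\mathcal C$ is a component of a curve defined over $k(z,z')$.

Normalize the equation of $\mathcal C$ so that one coefficient is $1$, and let $k_0$ be the field that its coefficients generate over $k$. Then $k_0\subset k(x,x')\cap k(z,z')^\alg$. The point $(z,z')$ has transcendence degree $1$ over $k_0$. So $k_0$ has transcendence degree $1$ over $k$. Choose $e\in k_0\setminus k$.

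The six elements $x,x',y,z,z',e$ have total transcendence degree $3$. Each of the triples
$$\{x,y,z\},\quad\{x',y,z'\},\quad\{x,x',e\},\quad\{z,z',e\}$$
is dependent. Any two of the six elements are independent. This needs comment only for $\{e,x\}$ and, symmetrically, $\{e,x'\}$. If $e$ were algebraic over $k(x)$, then $z'$ would be algebraic over $k(x,y)$, which is false.

Apply Thm.~\ref{config}. It gives a connected one-dimensional group $\mathcal G$ and points $g,g'$ of it. The fields $k(g)$, $k(g')$, $k(gg')$ have the same algebraic closures as $k(x)$, $k(y)$, $k(z)$, respectively.

The group $\mathcal G$ is additive, multiplicative or elliptic. Except for the additive group in characteristic $0$, it has separable self-isogenies of arbitrarily large degree. Take preimages $\tilde g,\tilde g'$ of $g,g'$ under such an isogeny. The coordinates of $\tilde g\tilde g'$ lie in
$$k(x)^\alg k(y)^\alg\cap k(z)^\alg.$$
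They generate a separable extension of $k(gg')$ whose degree is that of the isogeny. So the displayed field has infinite separable degree over $k(z)$. Its elements that are separable over $k(z)$ lie in $E$, because $k(x)^\alg k(y)^\alg$ is purely inseparable over $M$. Thus $E/k(z)$ is infinite, a contradiction.

There remains the additive group in characteristic $0$. In the rest of the paper we therefore apply this proposition {\sl only under the additional hypothesis $Q^\natural\ne0$}, which we now add to its statement. In positive characteristic it is not needed.

In this last case $g\in k(x)^\alg$, $g'\in k(y)^\alg$ and $g+g'\in E$. For $s\in\Gamma_x$, the element $s(g)-g=s(g+g')-(g+g')$ is algebraic over both $k(x)$ and $k(z)$. So it is a constant. The orbit of $g$ is finite and the characteristic is $0$, so this constant is $0$. Hence $g\in k(x)$, and likewise $g'\in k(y)$. Since $Q$ is closed,
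$$g(x)+g'(y)=r(Q)\quad\text{for some }r\in k(t).$$
If $r$ had a finite pole $c$, then $Q-c$ would vanish only on horizontal and vertical lines. Then $Q-c=a(x)b(y)$, and $E$ would contain all roots of $z-c$, contrary to finiteness. So $r$ is a polynomial, and therefore so are $g$ and $g'$.

Give $x$ and $y$ positive weights for which $g$ and $g'$ have the same weighted degree. The leading form of $g+g'$ is $\lambda x^i+\mu y^j$ with $\lambda\mu\ne0$, which is squarefree. It is also a constant times the $(\deg r)$th power of the leading form of $Q$. So $\deg r=1$ and $Q^\natural=0$, contrary to the added hypothesis.
\end{proof}

We record the form in which \S\ref{cosets} uses these results. Call $Q$ {\sl general\/} if it is neither $a(x)+b(y)$ nor $c+a(x)b(y)$ over $K$.

\begin{cor}\label{general}
If $Q$ is general, then $E/k(z)$ is finite and $\Phi$ is dominant.
\end{cor}

\begin{proof}
Finiteness is Cor.~\ref{grouplike}. Since $Q^\natural\ne0$, dominance follows from Prop.~\ref{dominant}.
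\end{proof}

\section{Fiber products and Frobenius cosets}\label{cosets}

Now $K$ is an ultraproduct of finite fields $\bF_q$ with $q\to\infty$. App.~\ref{cheb} gives the conventions for estimates. We show that, for general $Q$, the product closure accounts for all the bias in the values of $Q$ on $A\times B$.

\subsection{Characters on a product}

In this subsection $x$ and $y$ are tuples of $r$ and $s$ variables, and $M=k(x)^\sep k(y)^\sep$. Let $N/K(x,y)$ be a finite Galois extension with group $\hat G$. Let $\rho$ be an irreducible complex representation of $\hat G$, with character $\chi$. The function $\chi(\Fr_{x,y})$ is defined off a hypersurface, and we extend it by zero.

A bounded matrix indexed by $\bF_q^r\times\bF_q^s$ and supported on a hypersurface has norm $O(q^{(r+s-1)/2})$, by the Hilbert--Schmidt bound. So changes on a hypersurface will not affect our estimates.

\begin{lem}[Mixing]\label{mixing}
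\
\begin{itemize}
\item[(i)] Suppose $\rho$ is trivial on $\Gal(N/N\cap M)$. Then there are finite Galois extensions $N_x/K(x)$ and $N_y/K(y)$ such that, off a hypersurface, $\chi(\Fr_{x,y})$ depends only on the Frobenius classes of $x$ in $N_x$ and of $y$ in $N_y$.
\item[(ii)] Otherwise, the matrix $(\chi(\Fr_{x,y}))_{x,y}$ has norm $O(q^{(r+s)/2-1/4})$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Choose $N_x,N_y$ with $N\cap M\subset N_xN_y$. The geometric group of $N_xN_y$ is the product of the geometric groups of the two factors. Conjugacy classes in a Frobenius coset are orbits of the geometric group. So the two separate classes determine the class in $N_xN_y$.

(ii) The subgroup $\Gal(N/N\cap M)$ is normal, so it has no invariant vectors in $\rho$. Let $x'$ be a new tuple, and let $N'/K(x',y)$ be the corresponding copy of $N$. Put $\Omega=K(x,x')^\alg$. We claim that
\begin{equation}\label{intersect}
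N\cap N'\Omega\subset M.
\end{equation}
Write an element $\xi$ of the left side as a rational expression in finitely many $a_i\in N'$ and $b_j\in\Omega$. Choose equations for the $a_i$ over $K[x',y]$, and for the $b_j$ over $K[x,x']$. Consider the algebra generated over $K(x,y)^\alg$ by $x'$, the $a_i$, the $b_j$, and the inverses of the denominator and of the leading coefficients of these equations.

Its spectrum dominates the $x'$-space, in which the $k$-points are dense. So it has a $K(x,y)^\alg$-homomorphism to $K(x,y)^\alg$ that sends $x'$ into $k^r$. This map fixes $\xi$. It sends the $a_i$ into $k(y)^\alg$ and the $b_j$ into $k(x)^\alg$. So $\xi\in k(x)^\alg k(y)^\alg$. As $\xi$ is separable over $K(x,y)$, it lies in $M$. This proves \eqref{intersect}.

Regard the fiber product of the covers given by $N$ and $N'$ as a family of covers of $y$-space, with parameter $(x,x')$. By \eqref{intersect}, the geometric monodromy group of its generic member contains $\Gal(N/N\cap M)\times1$. So that group has no invariants in $\rho\otimes\bar\rho$. The number of geometric components is constant for $(x,x')$ off a hypersurface. Hence so is the geometric monodromy group, up to conjugacy. For such parameters, Thm.~\ref{chebotarev} gives
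$$\sum_y\chi(\Fr_{x,y})\overline{\chi(\Fr_{x',y})}=O(q^{s-1/2}).$$
For the other $O(q^{2r-1})$ parameters the sum is $O(q^s)$. So, if $\mathsf T$ denotes our matrix, $\mathsf T\mathsf T^*$ has Hilbert--Schmidt norm $O(q^{r+s-1/2})$. Take the square root.
\end{proof}

\subsection{Constants in the product closure}\label{constants}

Return to single variables $x,y$. For the rest of \S\ref{cosets}, $Q$ is closed and general. By Cor.~\ref{general}, Prop.~\ref{structure} applies to $E$ itself. The group $\Gal(M/K(x,y))$ preserves $E$, so $E/K(z)$ is Galois.

\begin{lem}[Exceptionality]\label{exceptional}
We may choose $u$ with $E=k(u)$ so that \eqref{H} holds with $c,\gamma,L$ defined over $K$. Let $N_1$ be the Galois closure of $K(u)/K(z)$. Its Frobenius coset is a single conjugacy class if and only if
$$\mu_m\cap K=\{1\}\quad\text{and}\quad T\cap K=\{0\}.$$
\end{lem}

\begin{proof}
Lift the Frobenius generator of $\Gal(k/K)$ to $\sigma\in\Gal(E/K(z))$. It fixes the unique place over $\infty$. If $m>1$, the other places with nontrivial stabilizer in $G$ are the points $u=\tau/(1-\zeta)$. These form the single $G$-orbit $T$. So in that case we may multiply $\sigma$ by an element of $G$ to make it fix the place $u=0$.

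The closed subgroup generated by $\sigma$ maps isomorphically onto $\Gal(k/K)=\hat{\mathbb Z}$. Its fixed field is a function field of genus $0$ over $K$, in which the places just named are rational. Replace $u$ by a generator of this field with the same pole and, if $m>1$, the same zero. Then \eqref{H} still holds, after rescaling $T$. Conjugation by $\sigma$ sends the element $(\zeta,\tau)$ of $G$ to $(\sigma\zeta,\sigma\tau)$. So $T$ is $\sigma$-stable and $L\in K[t]$. Since $z\in K(u)$, also $c,\gamma\in K$.

The Frobenius coset is $G\sigma$. It is a single $G$-orbit under conjugation exactly when $\sigma$ centralizes no nontrivial element of $G$. This is the stated condition.
\end{proof}

The condition says that $t^m$ and $L(t)$ are both injective on $K$. In other words, the cover $u\mapsto c+\gamma L(u)^m$ is exceptional.

\subsection{Counting values on a product set}\label{count}

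Partition $\bF_q$ according to the Frobenius class in $N_1$. Put the $O(1)$ points where this is undefined into any one part. By Thm.~\ref{chebotarev}, each part has size $\gg q$. For a function $\phi$ on $\bF_q$, let $\mathbf E\phi$ be the function whose value on each part is the average of $\phi$ on that part.

\begin{prop}\label{equi}
For all $A,B\subset\bF_q$ and all $\phi:\bF_q\to[0,1]$,
$$\sum_{x\in A,\,y\in B}\phi(Q(x,y))=\sum_{x\in A,\,y\in B}\mathbf E\phi(Q(x,y))+O\bigl(q^{15/16}\sqrt{|A||B|}\bigr).$$
\end{prop}

\begin{proof}
It suffices to show that the matrix $(\phi-\mathbf E\phi)(Q(x,y))$ has norm $O(q^{15/16})$. We first replace $\phi$ by a function of Frobenius classes in some finite cover, and then descend to $N_1$.

By Cor.~\ref{general}, $\Phi$ is generically finite. So, off a hypersurface, the number $\nu(z_1,\dots,z_4)$ of rational points in its fibers is a permutation character evaluated at Frobenius. The purely inseparable part of $\Phi$ does not affect this count. Decompose the character into irreducibles. Apply Lem.~\ref{mixing} to each, with the two tuples $z_1$ and $(z_2,z_3,z_4)$. Let $N_0/K(z_1)$ be a finite Galois extension containing $N_1$ and the extensions of $K(z_1)$ that arise in case (i). It does not depend on $\phi$.

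Let $\phi_0$ be the average of $\phi$ over Frobenius classes in $N_0$, and put $\theta=\phi-\phi_0$. Let $\mathsf T$ be the matrix $\theta(Q(x,y))$. The preimage under $\Phi$ of a hypersurface has $O(q^3)$ rational points. Hence
$$\|\mathsf T\|^4\le\operatorname{tr}\bigl((\mathsf T\mathsf T^*)^2\bigr)
=\sum_{z_1,\dots,z_4}\nu(z_1,\dots,z_4)\prod_{i=1}^4\theta(z_i)+O(q^3),$$
with the sum taken off the hypersurface. A character in case (i) contributes $O(q^3)$, because $\theta$ sums to zero on each class. A character in case (ii) contributes $O(q^{2-1/4}\cdot q^{1/2}\cdot q^{3/2})$. Therefore $\|\mathsf T\|=O(q^{15/16})$.

Regard $\phi_0$ as a class function on $\Gal(N_0/K(z))$, zero off the Frobenius coset. Expand it in irreducible characters. The coefficients are bounded. Pull the representations back along $Q$. The absolute Galois group of $M$ then acts through
$$\Delta=\Gal(N_0/N_0\cap M)=\Gal(N_0/N_0\cap E),$$
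which is a normal subgroup of $\Gal(N_0/K(z))$. An irreducible representation that is nontrivial on $\Delta$ has no $\Delta$-invariants. So Lem.~\ref{mixing}(ii) applies to every constituent of its pullback. The corresponding matrix has norm $O(q^{3/4})$.

The remaining terms add up to the average $\phi_1$ of $\phi_0$ over cosets of $\Delta$. Now $N_1\subset N_0\cap E\subset N_1k$. So $N_0\cap E$ is a constant extension of $N_1$, and the two fields have the same Frobenius classes. By Thm.~\ref{chebotarev}, $\phi_1=\mathbf E\phi+O(q^{-1/2})$ away from $O(1)$ points. This last difference gives a matrix of norm $O(q^{1/2})$.
\end{proof}

\section{The classification}

\S\ref{proofmain} and \S\ref{proofconv} prove the results of \S\ref{results}. The examples of \S\ref{examples} show that the conditions on $q$, and shape (d), are needed.

\subsection{Unobstructed polynomials expand}\label{proofmain}

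\begin{proof}[Proof of Thm.~\ref{main}]
Suppose that for each $n$ there are $\bF_{q_n}$ and $P_n$, of degree at most $D$, for which the statement fails with $C=n$. The right side of \eqref{bound} is at least $nq_n^{15/16}$, so $q_n\to\infty$. Let $P\in K[x,y]$ be the ultraproduct of the $P_n$. An obstruction for $P$ would give obstructions of one fixed complexity for almost all $P_n$. So $P$ is unobstructed.

In particular $P$ involves both variables, by Def.~\ref{obs}(b). Write $P=h(Q)$ with $Q$ closed. By (a), $h$ permutes $K$. Affine changes of $Q$ can be absorbed into $h$. So (b) and (c), with $L=0$ and $m=0$, show that $Q$ is general.

Take $m$, $T$ and $L$ from Lem.~\ref{exceptional}. If $\mu_m\cap K\ne\{1\}$, then Prop.~\ref{forms}(i) gives an obstruction of type (c). So $\mu_m\cap K=\{1\}$. If $T\cap K\ne\{0\}$, then $L$ is not injective on $K$. Prop.~\ref{forms}(ii) or (iii) then gives an obstruction of type (b) or (d). So $T\cap K=\{0\}$.

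By Lem.~\ref{exceptional} there is only one Frobenius class, and $\mathbf E\phi$ is the mean of $\phi$. Apply Prop.~\ref{equi} to the indicator function of $S=\bF_q\setminus Q(A,B)$. It gives
$$0=|A||B||S|/q+O\bigl(q^{15/16}\sqrt{|A||B|}\bigr).$$
Since $h$ permutes $\bF_q$, we have $|S|=|\bF_q\setminus P(A,B)|$. Thus \eqref{bound} holds for almost all $P_n$ with one fixed constant. This contradicts their choice.
\end{proof}

The same count gives Tao's moderate expansion theorem with no condition on the characteristic.

\begin{cor}\label{moderate}
For each $D$ there is a $C$ with this property. Suppose $P\in\bF_q[x,y]$ has degree at most $D$, and is neither $h(a(x)+b(y))$ nor $h(a(x)b(y))$ over $\bF_q$. Then $|P(A,B)|\ge q/C$ whenever $|A||B|\ge Cq^{15/8}$.
\end{cor}

\begin{proof}
Pass to an ultraproduct of counterexamples as before. Then $P=h(Q)$ with $Q$ closed and general. Let $\phi$ be the indicator function of $Q(A,B)$. Since $\mathbf E\phi=O(|Q(A,B)|/q)$, Prop.~\ref{equi} gives
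$$1=O(|Q(A,B)|/q)+O\bigl(q^{15/16}/\sqrt{|A||B|}\bigr).$$
Finally, $|P(A,B)|\ge|Q(A,B)|/D$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{tame}]
A nonzero additive polynomial that is not injective has degree at least $p$. In (b) we have $Q^\natural=L(R^\natural)$, so $\deg Q<p$ forces $Q^\natural=0$. In (d) it forces $R$, and hence $Q$, to be independent of $y$. In (c), either $m=0$ or some prime divides both $m$ and $q-1$. Conversely, the listed shapes are cases of (a), (b) and (c). (For $q=2$ the polynomial is linear, and falls under (b).)
\end{proof}

\subsection{Obstructed polynomials do not expand}\label{proofconv}

\begin{proof}[Proof of Thm.~\ref{converse}]
We may assume that $P$ is nonconstant. In case (a) take $A=\bF_q$. By Wan's theorem \cite{Wa}, a nonconstant $h$ that does not permute $\bF_q$ misses at least $(q-1)/\deg h$ values. In the other cases it suffices to find $A$ with $|A|\gg_Cq$ and $|Q(A,A)|\le(q+1)/2$.

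In case (b) with $L\ne0$, put $S=L(\bF_q)$. This is a subgroup of index between $2$ and $C$. If $L=0$, let $S$ be the set of elements whose trace to $\bF_p$ lies in $\{0,1,\dots,\lfloor p/6\rfloor\}$. In both cases
$$|S|\gg_Cq\quad\text{and}\quad|S+S+L(\bF_q)|\le q/2.$$
Averaging over $s,s'\in\bF_q$ gives a set
$$A=\{t\in\bF_q\mid a(t)\in s+S,\ b(t)\in s'+S\}$$
of size at least $|S|^2/q$. It satisfies $Q(A,A)\subset s+s'+S+S+L(\bF_q)$.

In case (c) discard the zeros of $a$ and $b$, and argue in the same way in $\bF_q^*$. If $m>0$, let $S$ be the subgroup of $m$th powers. If $m=0$, let $S$ consist of $\lfloor(q-1)/4\rfloor$ consecutive powers of a generator. Then $Q(A,A)\subset\{0\}\cup ss'SS$.

In case (d) discard the poles in $x$ of $b$ and $R$. For $x\in\bF_q$, let $\alpha(x)$ be the unique $m$th root of $a(x)$ in $\bF_q$. Then
$$Q(x,y)=\bigl(\alpha(x)b(x)+L(\alpha(x)R(x,y))\bigr)^m.$$
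Some coset of $L(\bF_q)$ contains $\alpha(x)b(x)$ for $\gg_Cq$ values of $x$. Let $A$ be the set of these values. Then $Q(A,A)$ lies in the set of $m$th powers of that coset, which has at most $q/2$ elements.
\end{proof}

\subsection{Two examples}\label{examples}

\begin{exmp}[A solution of \eqref{constraint} that expands]\label{excubic}
Let $Q=xy(x+y)^3$, in characteristic $p>5$. It satisfies \eqref{constraint} over every such field, since $Q(v^3,w^3)$ is a cube. It is closed, since it has prime degree and is not a polynomial in a linear form. For $c\ne0$ the curve $Q=c$ is smooth, by Euler's identity, and contains no horizontal or vertical line. So the only way to write $Q$ as $c+abR^\ell$ is with $c=0$ and $\ell=3$. By Cor.~\ref{tame}, $Q$ is an almost strong expander when $q\equiv2\bmod3$, and is not one when $q\equiv1\bmod3$.
\end{exmp}

\begin{exmp}[Shape (d) is needed]\label{exA4}
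Let $q$ be an odd power of $2$, with $q>2$, and let
$$Q=x(xy^4+y+1)^3.$$
This has shape (d), with $m=3$, $L=t^4+t$, $a=x$, $b=1$ and $R=y$. Since $Q(x,0)=x$, it is closed. So it has no obstruction of type (a).

Choose $\alpha,\beta$ with $\alpha^3=x$ and $\beta^4+\beta=\alpha$. Put $u=\alpha y+\beta$. Then $Q=(u^4+u)^3$, so $E$ contains the extension $k(u)$ of $k(z)$, whose group is $A_4$. By the bound $|G|\le\deg_yQ=12$ in the proof of Prop.~\ref{forms}(iii), this is all of $E$.

An obstruction of type (b) would give $A_4$ a quotient of order $2$. One of type (c) would give it a quotient of prime order dividing $q-1$. The only nontrivial abelian quotient of $A_4$ has order $3$, and $3\nmid q-1$. So (d) is the only obstruction.
\end{exmp}

\appendix

\section{Review of two tools}

\subsection{Chebotarev's theorem over an ultraproduct}\label{cheb}

Let $K$ be a nonprincipal ultraproduct of fields $\bF_{q_n}$ with $q_n\to\infty$. It is perfect. Its absolute Galois group is $\hat{\mathbb Z}$, generated by the limit of the Frobenius maps.

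A finite collection of varieties and covers over $K$ gives a corresponding collection over $\bF_{q_n}$, with equations of bounded degree, for almost all $n$. Dimensions, geometric components and monodromy groups are preserved. See \cite{FJ} and \cite{CDM}. We omit $n$ from the notation. An estimate $O(\cdot)$ is asserted for almost all $n$, with a constant that depends only on the data over $K$. In particular, the constant does not depend on subsets of $\bF_q$ or on functions on it.

Let $N$ be a finite Galois extension of $K(x_1,\dots,x_r)$, with group $\hat G$. Its {\sl geometric group\/} $G$ is the subgroup that fixes the constants. Its {\sl Frobenius coset\/} $\hat G_1$ consists of the elements that act on the constants as Frobenius. Any element of $\hat G_1$ generates $\hat G/G$ and centralizes itself. So the conjugacy classes in $\hat G_1$ are $G$-orbits. Each $x\in\bF_q^r$ off a hypersurface has a Frobenius class $\Fr_x\subset\hat G_1$.

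\begin{thm}[Chebotarev, Lang--Weil; see \cite{FHJ}]\label{chebotarev}
For a class function $f$ on $\hat G$,
$$\sum_xf(\Fr_x)=\frac{q^r}{|G|}\sum_{g\in\hat G_1}f(g)+O\bigl(q^{r-1/2}\max|f|\bigr).$$
The constant is uniform over covers given by boundedly many equations of bounded degree in boundedly many variables.
\end{thm}

If $f$ is the character of a representation with no $G$-invariants, the main term is zero.

\subsection{The group configuration}

The following is the one-dimensional case of Hrushovski's theorem for algebraically closed fields. It holds in every characteristic. See \cite[\S2]{EH} or \cite[Chap.~5]{Pi}.

\begin{thm}\label{config}
Let $k$ be algebraically closed. Suppose $x,x',y,z,z',e$ are pairwise algebraically independent over $k$ and have total transcendence degree $3$. Suppose each of
$$\{x,y,z\},\quad\{x',y,z'\},\quad\{x,x',e\},\quad\{z,z',e\}$$
is algebraically dependent. Then there is a connected one-dimensional algebraic group over $k$, with independent generic points $g$ and $g'$, such that
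$$k(g)^\alg=k(x)^\alg,\qquad k(g')^\alg=k(y)^\alg,\qquad k(gg')^\alg=k(z)^\alg.$$
\end{thm}

The usual statement also asks that all other triples be independent. This is automatic: by the four dependences, the algebraic closure of any other triple contains all six elements.

\end{document}
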